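\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{times,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Density and small perturbations in Fock spaces]{Density characterises sampling and interpolation in Fock spaces of several
variables, up to small perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
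\begin{abstract}
We show that, in Fock spaces of any number of variables, a sequence can be made interpolating or sampling by an arbitrarily small
displacement of its points exactly when it satisfies the density condition known from one variable. The proof rests on a quantitative form
of Rado's transversal theorem. It also gives converses, in the same sense, to Landau's density theorem for band-limited functions and to
the density theorem for Gabor systems.
\end{abstract}
\maketitle

\section{Introduction}
We ask how much the density of a sequence $\Lambda\subset\C^n$ says about the values that the functions of a Fock space take on $\Lambda$.
Our answer is valid for a large class of spaces, but it is best explained first for the Bargmann-Fock space
$$\calf^2=\Bigl\{f\in H(\C^n):\|f\|^2=\int_{\C^n}|f(z)|^2e^{-2|z|^2}\,dz<+\infty\Bigr\},$$
where $dz$ is Lebesgue measure. By a \textit{sequence} we always mean a countable family of points, with repetitions allowed and counted,
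that has a bounded number of points in each ball of radius one.

\begin{defn}
A sequence $\Lambda$ is \textit{interpolating for $\calf^2$} if, whenever $\sum_\lambda|c_\lambda|^2e^{-2|\lambda|^2}$ is finite, some
$f\in\calf^2$ takes the value $c_\lambda$ at each $\lambda\in\Lambda$. It is \textit{sampling for $\calf^2$} if
$\sum_\lambda|f(\lambda)|^2e^{-2|\lambda|^2}$ is comparable to $\|f\|^2$ for $f\in\calf^2$.
\end{defn}

The upper and lower uniform densities of a sequence in $\R^d$ are
$$\cald^+(\Lambda)=\limsup_{R\to\infty}\sup_Q\frac{\#(\Lambda\cap Q)}{|Q|},\qquad
\cald^-(\Lambda)=\liminf_{R\to\infty}\inf_Q\frac{\#(\Lambda\cap Q)}{|Q|},$$
where $Q$ runs over the translates of $[0,R)^d$ and $|Q|$ is the volume. In one complex variable these two numbers settle the matter.

\begin{thm}[Seip and Wallst\'en \cite{Se,SW}, see also \cite{Ly}]\label{SeWa}
Let $n=1$. A uniformly separated sequence is interpolating for $\calf^2$ if and only if $\cald^+(\Lambda)<2/\pi$, and sampling for
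$\calf^2$ if and only if $\cald^-(\Lambda)>2/\pi$.
\end{thm}

This was extended to general weights in \cite{BO,OS,MMO}, and Buckley, Massaneda and Ortega-Cerd\`a \cite{BMO} went on to describe the
traces on lattices whose density is exactly critical. A basic tool of this theory is an entire function with prescribed zeros and known
growth, such as the Weierstrass $\sigma$-function. When $n\geq2$ zeros are never isolated, and only half of Theorem~\ref{SeWa} survives.
The density conditions, with critical value $(2/\pi)^n$, are still necessary. This is due to Lindholm \cite{Li} and, with strict
inequalities, to Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero \cite{GHOR}.

To see that they are far from sufficient, consider
\begin{equation}\label{product}
\Lambda=a(\Z+i\Z)\times b(\Z+i\Z)\subset\C^2,\qquad b^2<\frac\pi2<a^2.
\end{equation}
The $\sigma$-function of the first factor belongs to $\calf^2$ and vanishes on $\Lambda$, so $\Lambda$ is not sampling. The points on the
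line $z_1=0$ are too dense for interpolation on that line, so $\Lambda$ is not interpolating. Yet the density $(ab)^{-2}$ can be any
positive number.

We shall show that every obstruction of this kind, indeed every obstruction other than density, is unstable.

\begin{defn}
An \textit{$\epsilon$-perturbation} of $\Lambda$ is a sequence $(z_\lambda)_{\lambda\in\Lambda}$ with $|z_\lambda-\lambda|\leq\epsilon$
for all $\lambda$.
\end{defn}

For the Bargmann-Fock space our result reads as follows.

\begin{thm}\label{classical}
Let $\Lambda$ be a sequence in $\C^n$, $n\geq1$.
\begin{itemize}
\item $\Lambda$ has, for every $\epsilon>0$, an $\epsilon$-perturbation that is interpolating for $\calf^2$ if and only if
$\cald^+(\Lambda)<(2/\pi)^n$.
\item $\Lambda$ has, for every $\epsilon>0$, an $\epsilon$-perturbation that is sampling for $\calf^2$ if and only if
$\cald^-(\Lambda)>(2/\pi)^n$.
\end{itemize}
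\end{thm}

Both properties persist under small displacements. Thus the theorem of Seip and Wallst\'en holds in every dimension for an open and dense
set of sequences. We shall prove this for all weights whose complex Hessian is comparable to the identity. In fact analyticity enters only
through unique continuation, and the same theorem applies to Gabor systems and to functions with an arbitrary compact spectrum.

Earlier results on sufficiency are of two kinds. There are criteria that apply to a given sequence, but in several variables they generally
lose a factor in the density. For example, the criterion of Luef and Wang \cite{LW} for transcendental lattices loses $n^n/n!$. (They ask
whether density alone decides for almost every lattice. That is a different notion of genericity, which we do not address.) There are also
constructions of \emph{some} sampling or interpolating sequence with density close to critical. See \cite{GHOR} for Fock spaces, \cite{BCL}
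for localised frames, and \cite{BV} for a recent general result on Riesz sequences. For band-limited functions, Olevskii and Ulanovskii
\cite{OU} found small perturbations of the integers that are sampling for all compact spectra of measure less than one, and Matei and Meyer
\cite{MM} proved the analogous property for simple quasicrystals. Both arguments rely on the arithmetic structure of the sequence. In
Theorem~\ref{classical} the sequence is arbitrary, nothing is lost in the density, and the displacement is as small as we wish.

The proof has two steps. The functions that vanish on an interpolating sequence form a subspace with much the same structure as the whole
space, and with a correspondingly smaller density. It is therefore enough to prove the theorem with the loss of an \emph{absolute} factor
in the density, provided that we prove it for all such subspaces, because $\Lambda$ can then be inserted in finitely many thin layers. To
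insert one layer we must choose a point near each $\lambda$ so that the reproducing kernels at these points are independent in a stable
sense. For mere linear independence this is the subject of a theorem of Rado \cite{Ra}, and we prove a stable version of it. We rescale the
kernels by minimising a determinant, an idea of Barthe \cite{Ba} and Forster \cite{Fo}, and then choose the points with the theorem of
Marcus, Spielman and Srivastava \cite{MSS}, in the manner of \cite{BL,Bo}. The main new estimate is a maximum principle which shows that
the scaling factors stay bounded.

Section~2 introduces the class of spaces and checks that it contains our examples. The results are stated in Section~3. In Section~4 we
derive two selection principles from \cite{MSS}, and in Section~5 we prove the stable form of Rado's theorem. The proofs of the results of
Section~3 are completed in Section~6.

We write $A\lesssim B$ when $A\leq CB$ with a constant that does not depend on the quantities being varied, and $A\simeq B$ when this holds
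in both directions. The operator $f\mapsto\langle f,v\rangle u$ is denoted by $u\otimes v$. Eigenvalues are counted with multiplicity.

\section{Technical Preliminaries}
Here we isolate the three properties of Fock spaces that the proof uses, draw their first consequences, and verify them in the examples.

\subsection{Admissible spaces}
A kernel or matrix $L(x,y)$, indexed by points of $\R^d$, \textit{decays rapidly} if $|L(x,y)|\leq C_N(1+|x-y|)^{-N}$ for every $N$. Let
$\calh$ be a closed subspace of $L^2(\R^d)$ that consists of continuous functions and has a reproducing kernel. We write
$f(x)=\langle f,k_x\rangle$ and $K(x,y)=k_y(x)$.

\begin{defn}\label{adm}
The space $\calh$ is \textit{admissible} if the following hold.
\begin{itemize}
\item[(A)] $K$ decays rapidly and $K(x,x)\simeq1$.
\item[(B)] $\min_{|c|=1}\|k_x-ck_y\|\to0$ uniformly as $|x-y|\to0$.
\item[(C)] For all $\epsilon,R,\eta>0$ there is a constant $C$ such that, for all $x\in\R^d$ and $f\in\calh$,
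$$\int_{B(x,R)}|f|^2\leq C\int_{B(x,\epsilon)}|f|^2+\eta\int_{\R^d}\frac{|f(y)|^2\,dy}{(1+|x-y|)^{d+1}}.$$
\end{itemize}
\end{defn}

Condition (C) is a uniform version of the identity principle. In this subsection and the next $\calh$ is admissible.

By (A) and Schur's test, restriction to a sequence $\Lambda$ is a bounded map from $\calh$ to $\ell^2(\Lambda)$. Let $V$ be a closed
subspace of $\calh$, with orthogonal projection $P_V$. We call $\Lambda$ \textit{interpolating for $V$} if restriction maps $V$ onto
$\ell^2(\Lambda)$, and \textit{sampling for $V$} if it is bounded below on $V$. Equivalently, $(P_Vk_\lambda)$ is a Riesz sequence,
respectively a frame for $V$.

We denote by $\calp(\Lambda)$ the set of all bounded perturbations of $\Lambda$, with the distance $\sup_\lambda|z_\lambda-z'_\lambda|$. It
is a complete metric space.

\begin{lemma}\label{stable}
Let $(z_\lambda)$ and $(z'_\lambda)$ be $1$-perturbations of $\Lambda$ at distance at most $\delta$ from each other. There are unimodular
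numbers $c_\lambda$ such that
$$\sum_{\lambda}|f(z_\lambda)-c_\lambda f(z'_\lambda)|^2\leq\omega(\delta)\|f\|^2,\qquad f\in\calh,$$
where $\omega$ depends only on $\calh$ and $\Lambda$, and $\omega(\delta)\to0$ as $\delta\to0$. In particular the interpolating sequences
and the sampling sequences form open subsets of $\calp(\Lambda)$.
\end{lemma}
\begin{proof}
By (B) we can choose $c_\lambda$ so that the norms of the vectors $k_{z_\lambda}-\bar c_\lambda k_{z'_\lambda}$ tend to zero uniformly with
$\delta$. By (A) the entries of their Gram matrix are also $O((1+|\lambda-\mu|)^{-d-1})$. By Schur's test the norm of this matrix tends to
zero, which is the estimate. The last assertion follows because surjectivity and boundedness from below are open conditions on an operator.
\end{proof}

Let $\calq_R$ be the tiling of $\R^d$ by the cubes $Rj+[0,R)^d$, $j\in\Z^d$. Condition (C) will be used only through the next lemma.

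\begin{lemma}\label{propag}
Let $\Lambda$ be a sequence, $0<\epsilon\leq1$ and $R\geq1$. There are $t>0$ and points $p_1,\dots,p_m$ with $|p_i|\leq\epsilon$ that have
the following property. If $U\subset\Lambda$, and $\Omega$ is a union of cubes of $\calq_R$ each of which contains a point of $U$, then for
$f\in\calh$
$$\int_\Omega|f|^2\geq\frac12\|f\|^2\quad\Longrightarrow\quad\sum_{\lambda\in U}\sum_{i=1}^m|f(\lambda+p_i)|^2\geq t\|f\|^2.$$
\end{lemma}
\begin{proof}
Let $I=[-\epsilon/\sqrt d,\epsilon/\sqrt d]^d$. Pick one point of $U$ in each cube of $\Omega$, apply (C) there with radii
$\epsilon/\sqrt d$ and $R\sqrt d$, and add. The last terms add up to at most $C_d\eta\|f\|^2$, and we take $\eta=1/(4C_d)$. The hypothesis
on $f$ then gives
$$\sum_{\lambda\in U}\frac1{|I|}\int_{\lambda+I}|f|^2\geq2t\|f\|^2,$$
with $t>0$ independent of $U$, $\Omega$ and $f$. Cut $I$ into $m$ equal cubes $p_i+I'$, where $I'$ is centred at the origin. If $m$ is
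large, Lemma~\ref{stable} and the Cauchy-Schwarz inequality give
$$\sum_{\lambda\in\Lambda}\bigl||f(\lambda+p_i+u)|^2-|f(\lambda+p_i)|^2\bigr|\leq t\|f\|^2$$
for all $i$ and all $u\in I'$. It remains to average over $i$ and $u$.
\end{proof}

\subsection{Densities and subspaces defined by zeros}
A closed subspace $V\subset\calh$ is \textit{localised} if its reproducing kernel $K_V$ decays rapidly. We put $d\nu_V=K_V(x,x)\,dx$ and
$\nu=\nu_\calh$. The densities of a sequence relative to $\calh$ are
$$\cald^+_\calh(\Lambda)=\limsup_{R\to\infty}\sup_Q\frac{\#(\Lambda\cap Q)}{\nu(Q)},\qquad
\cald^-_\calh(\Lambda)=\liminf_{R\to\infty}\inf_Q\frac{\#(\Lambda\cap Q)}{\nu(Q)},$$
with $Q$ as in the Introduction. The densities $\cald_\calh^\pm(V)$ of a subspace are defined in the same way, with $\nu_V(Q)$ in the
numerator. Boundary layers of bounded width are negligible, and this has three familiar consequences. All elements of $\calp(\Lambda)$ have
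the same densities. A bound on the quotients that holds for all cubes of a single tiling $\calq_R$ also holds for the densities. Finally,
balls may be used instead of cubes.

We need Jaffard's theorem \cite{Ja}: for $N>d$, the matrices with entries $O((1+|\lambda-\mu|)^{-N})$ form a Banach algebra that contains
the inverse of each of its elements that is invertible on $\ell^2$. This is valid for matrices indexed by any sequence, since a sequence is
a bounded perturbation of a subset of a sufficiently fine lattice. It follows that inverses and Riesz projections of rapidly decaying
matrices decay rapidly.

\begin{lemma}\label{zeros}
Let $Z$ be interpolating for $\calh$, and let $\calh_Z$ be the subspace of functions that vanish on $Z$. Then $\calh_Z$ is localised, and
$$\cald^-_\calh(\calh_Z)=1-\cald^+_\calh(Z),\qquad \cald^+_\calh(\calh_Z)=1-\cald^-_\calh(Z).$$
If a sequence $W$ is interpolating (sampling) for $\calh_Z$, then $Z\cup W$ is interpolating (sampling) for $\calh$.
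\end{lemma}
\begin{proof}
Write $V=\calh_Z$. The matrix $G=(K(z,w))_{z,w\in Z}$ is invertible, so $G^{-1}$ decays rapidly, and so does
$$K_V(x,y)=K(x,y)-\sum_{z,w\in Z}K(x,z)G^{-1}(z,w)K(w,y).$$
On the diagonal we get $K(x,x)-K_V(x,x)=\sum_zh_z(x)$, where
$$h_z(x)=\sum_wK(x,z)G^{-1}(z,w)K(w,x).$$
This decays rapidly in $|x-z|$, and $\int h_z=\sum_wG^{-1}(z,w)K(w,z)=1$. Hence for a cube $Q$ of side $R\geq1$
$$\nu(Q)-\nu_V(Q)-\#(Z\cap Q)=\sum_{z\notin Q}\int_Qh_z-\sum_{z\in Q}\int_{Q^c}h_z=O(R^{d-1}),$$
which gives the densities.

If $W$ is interpolating for $V$, we interpolate on $Z$ first and then correct the values on $W$ with a function of $V$. If $W$ is sampling
for $V$ and $f\in\calh$, we take $g\in\calh$ with $g=f$ on $Z$ and $\|g\|\lesssim\|f\|_{\ell^2(Z)}$. Then $f-g\in V$, so
$\|f-g\|\lesssim\|f\|_{\ell^2(W)}+\|g\|$, and therefore $\|f\|\lesssim\|f\|_{\ell^2(Z\cup W)}$.
\end{proof}

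\subsection{Generalised Fock spaces}
Let $\phi\in\mathcal C^2(\C^n)$ be a real function whose complex Hessian satisfies
\begin{equation}\label{hess}
c^{-1}I\leq(\phi_{j\bar k})\leq cI
\end{equation}
for some constant $c$. The space $\calf^2_\phi$ consists of the entire functions $f$ with $fe^{-\phi}\in L^2(\C^n)$. We identify it with
$\calh=\{fe^{-\phi}:f\in\calf^2_\phi\}$, so that $d=2n$. Condition (A) is known, even with exponential decay; see \cite{De,Li,GHOR}.

We also use the following standard fact, which comes from the Poincar\'e lemma and uniform estimates for $\bar\partial$ in a ball (see
\cite{Li}). If $\psi$ is real and $|\psi_{j\bar k}|\leq\delta$ on $B(z,2\rho)$ for all $j,k$, then there is a holomorphic function $h$ with
\begin{equation}\label{ddbar}
|\psi-\re h|\leq C_\rho\delta\quad\text{on }B(z,\rho).
\end{equation}

\begin{lemma}\label{fock}
The space $\calf^2_\phi$ is admissible. Moreover, uniformly over cubes whose side tends to infinity,
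\begin{equation}\label{MA}
\nu(Q)=\Bigl(\frac2\pi\Bigr)^n\int_Q\det(\phi_{j\bar k})+o(|Q|).
\end{equation}
\end{lemma}
\begin{proof}
On a ball $B(z,2R)$ write $\phi=\re h+\psi$, with $\psi$ bounded independently of $z$. For $f\in\calf^2_\phi$ the function $F=fe^{-h}$ is
holomorphic there and $|F|\simeq|f|e^{-\phi}$. Montel's theorem and the identity principle give, for every $\eta>0$, a constant $C$ such
that
$$\int_{B(z,R)}|F|^2\leq C\int_{B(z,\epsilon)}|F|^2+\eta\int_{B(z,2R)}|F|^2$$
for all holomorphic $F$, and (C) follows. Since $\psi$ and $\Delta\psi$ are bounded, $\nabla\psi$ is bounded on $B(z,R)$. Hence
$Fe^{-\psi}$ has Lipschitz constant $O(\|f\|)$ on that ball. It differs from $fe^{-\phi}$ by a unimodular factor that does not depend on
$f$, which proves (B).

Formula \eqref{MA} serves only to express the densities in terms of $\phi$. Let $\phi^r$ be the convolution of $\phi$ with a radial
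mollifier of scale $r$. It also satisfies \eqref{hess}, and $v=\phi^r-\phi$ is bounded because $\Delta\phi$ is. We first check that, for
fixed $r$, replacing $\phi$ by $\phi^r$ changes both $\nu(Q)$ and the integral in \eqref{MA} by $O(R^{2n-1})$, where $R$ is the side of
$Q$.

Let $K^r$ be the kernel that corresponds to $\phi^r$. Then $L(x,y)=e^{v(x)}K^r(x,y)e^{-v(y)}$ decays rapidly and is the kernel of an
oblique projection onto $\calh$. As operators $KL=L$ and $LK=K$, so
$$K^r(x,x)-K(x,x)=\int\bigl(K(x,y)L(y,x)-L(x,y)K(y,x)\bigr)\,dy.$$
The integrand is antisymmetric. When we integrate over $x\in Q$ only $Q\times Q^c$ contributes, and it gives $O(R^{2n-1})$. Next,
$(i\partial\bar\partial\phi^r)^n-(i\partial\bar\partial\phi)^n=i\partial\bar\partial v\wedge\Theta$, where $\Theta$ is a closed form with
bounded coefficients. Integrating against a cut-off that is $1$ on $Q$ and $0$ at distance $1$ from $Q$, and moving both derivatives from
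$v$ to the cut-off, we again get $O(R^{2n-1})$.

It remains to show that $K^r(z,z)-(2/\pi)^n\det(\phi^r_{j\bar k}(z))\to0$ uniformly as $r\to\infty$. Recall that $K^r(z,z)$ is the supremum
of $|f(z)|^2e^{-2\phi^r(z)}$ over the unit ball of $\calf^2_{\phi^r}$. Translate so that $z=0$ and put
$q(w)=\sum\phi^r_{j\bar k}(0)w_j\bar w_k$. The functions $\phi^r_{j\bar k}$ have gradient $O(1/r)$. So \eqref{ddbar} gives, for each fixed
$\rho$,
$$\phi^r=\re h+q+O_\rho(1/r)\quad\text{on }B(0,\rho).$$
Since $q(e^{i\theta}w)=q(w)$, every holomorphic $F$ satisfies
$$|F(0)|^2\int_{B(0,\rho)}e^{-2q}\leq\int_{B(0,\rho)}|F|^2e^{-2q}.$$
Taking $F=fe^{-h}$ bounds $K^r(0,0)$ from above. For the lower bound take $f=\chi e^h-u$, where $\chi$ is a cut-off in $B(0,\rho)$ equal to
$1$ on $B(0,\rho/2)$ and $u$ is H\"ormander's solution of $\bar\partial u=e^h\bar\partial\chi$. For large $r$ we have
$\int|u|^2e^{-2\phi^r}\lesssim\int_{|w|>\rho/2}e^{-2q}$. The same bound holds for $|u(0)|^2e^{-2\phi^r(0)}$, because $u$ is holomorphic on
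$B(0,\rho/2)$. Letting first $r$ and then $\rho$ tend to infinity, we find that $K^r(0,0)$ differs by $o(1)$ from
$(\int e^{-2q})^{-1}=(2/\pi)^n\det(\phi^r_{j\bar k}(0))$.
\end{proof}

\subsection{Gabor systems and band-limited functions}\label{others}
In the remaining examples (C) follows from one compactness argument. Suppose that $\calh$ is contained in a space of continuous $L^2$
functions whose moduli form a translation invariant set, and which are reproduced by an integral operator $L$ with rapidly decaying kernel.
Suppose also that $LF$ is real analytic for every $F$ in the weighted space $L^2((1+|y|)^{-d-1}dy)$. We need only prove (C) for the larger
space at $x=0$. If it failed, there would be functions $f_j$ of weighted norm one with $\int_{B(0,\epsilon)}|f_j|^2\to0$ and
$\int_{B(0,R)}|f_j|^2\geq\eta$. Passing to a subsequence with weak limit $F$, we get $f_j=Lf_j\to LF$ pointwise and locally boundedly. Then
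$LF$ vanishes on $B(0,\epsilon)$ but not on $B(0,R)$, which is impossible.

Let $g\in L^2(\R^n)$ have norm one and satisfy
\begin{equation}\label{window}
|g(s)|+|\hat g(s)|\lesssim e^{-a|s|}
\end{equation}
for some $a>0$. For $z=(x,\xi)\in\R^{2n}$ put $g_z(s)=e^{2\pi i\xi\cdot s}g(s-x)$. The map $f\mapsto\langle f,g_z\rangle$ is an isometry of
$L^2(\R^n)$ onto a space $\calh_g\subset L^2(\R^{2n})$ with kernel $K(z,w)=\langle g_w,g_z\rangle$. In particular $\nu$ is Lebesgue
measure. The decay of $\hat g$ makes $g$ holomorphic and bounded in a tube around $\R^n$, and by the two-constants theorem $g$ decays
exponentially in a thinner tube. Hence $z\mapsto g_z$ is a real analytic map into the Schwartz class. Together with the commutation
relations for time-frequency shifts, this gives (A) and (B). For $F$ in the weighted space, $KF(z)$ is the pairing of the tempered
distribution $\int F(w)g_w\,dw$ with $g_z$, so it is real analytic and (C) holds. Thus $\calh_g$ is admissible.

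For a bounded set $S\subset\R^d$ let $PW_S$ be the space of $f\in L^2(\R^d)$ whose Fourier transform
$\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ vanishes outside $S$. Its kernel decays slowly, so we approximate it.

\begin{lemma}\label{PW}
There is a countable family of admissible spaces $\calh$, for each of which $\nu(Q)/|Q|$ tends uniformly to a limit $s(\calh)$ as the side
of $Q$ grows, with the following properties. Let $\eta>0$.
\begin{itemize}
\item[(i)] If $S$ is bounded, open and non-empty, some $\calh$ in the family satisfies $\calh\subset PW_S$ and $s(\calh)>|S|-\eta$.
\item[(ii)] If $S$ is compact, some $\calh$ in the family satisfies $\calh\supset PW_S$ and $s(\calh)<|S|+\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $I$ be a closed cube of side $\ell$, let $0<\delta<1$, and let $I^\pm$ be the concentric cubes of side $(1\pm\delta)\ell$. Fix a smooth
$\theta\geq0$, supported in $I^+$ and equal to $1$ on $I^-$, such that $\sum_{j\in\Z^d}\theta(\xi+\ell j)^2=1$. The Schwartz functions
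$\ell^{-d/2}\check\theta(x-j/\ell)$, $j\in\Z^d$, are orthonormal. Their closed span $\mathcal M_I$ consists of the $f\in L^2$ for which
$\hat f$ is $\theta$ times an $\ell\Z^d$-periodic function. Hence $PW_{I^-}\subset\mathcal M_I\subset PW_{I^+}$, the kernel of
$\mathcal M_I$ decays rapidly, and $s(\mathcal M_I)=|I|$. We use only rational cubes and rational $\delta$.

For (i), choose finitely many cubes $I_j$ with the $I_j^+$ disjoint and contained in $S$, and with $\sum|I_j|>|S|-\eta$. Take
$\calh=\bigoplus\mathcal M_{I_j}$.

For (ii), choose $I$ and $\delta$ so that $S$ lies in the interior of $I^-$ and $|I|-|I^-|<\eta/2$. Apply (i), with $\eta/2$, to the
complement of $S$ in that interior. If $\calh'$ is the resulting space, take $\calh=\mathcal M_I\ominus\calh'$.

In both cases the kernel is a finite sum or difference of rapidly decaying kernels. It is bounded below on the diagonal, because $\calh$
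contains $PW_{S'}$ for some ball $S'$. Condition (B) follows from Bernstein's inequality. For (C) we use the argument above, with $L$ the
convolution with a Schwartz function whose Fourier transform has compact support and equals $1$ on a large ball.
\end{proof}

\section{Statement of the main results}
We start with the general theorem, from which the others follow.

\begin{thm}\label{main}
Let $\calh\subset L^2(\R^d)$ be admissible and let $\Lambda$ be a sequence in $\R^d$.
\begin{itemize}
\item[(i)] If $\cald^+_\calh(\Lambda)<1$, the interpolating sequences for $\calh$ are open and dense in $\calp(\Lambda)$.
\item[(ii)] If $\cald^-_\calh(\Lambda)>1$, the sampling sequences for $\calh$ are open and dense in $\calp(\Lambda)$.
\end{itemize}
\end{thm}

In Fock spaces this becomes a characterisation. Define $\cald^\pm_\phi(\Lambda)$ like $\cald^\pm(\Lambda)$, with the volume $|Q|$ replaced
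by the Monge-Amp\`ere mass $\int_Q\det(\phi_{j\bar k})$.

\begin{thm}\label{mainfock}
Let $\phi$ satisfy \eqref{hess} and let $\Lambda$ be a sequence in $\C^n$. The following are equivalent:
\begin{itemize}
\item[(a)] $\cald^+_\phi(\Lambda)<(2/\pi)^n$.
\item[(b)] Some bounded perturbation of $\Lambda$ is interpolating for $\calf^2_\phi$.
\item[(c)] The interpolating sequences for $\calf^2_\phi$ are open and dense in $\calp(\Lambda)$.
\end{itemize}
The same is true for sampling sequences, with $\cald^-_\phi(\Lambda)>(2/\pi)^n$ in \textup{(a)}.
\end{thm}

Theorem~\ref{classical} is the case $\phi(z)=|z|^2$. One perturbation can also serve many spaces at once. We say that a \textit{generic}
perturbation of $\Lambda$ has a property if the property holds on a dense $G_\delta$ subset of $\calp(\Lambda)$.

\begin{cor}\label{forms}
A generic perturbation $Z$ of a sequence $\Lambda\subset\C^n$ has the following property. For every positive definite Hermitian form $q$,
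the sequence $Z$ is interpolating for $\calf^2_q$ if and only if $\cald^+(\Lambda)<(2/\pi)^n\det q$, and sampling for $\calf^2_q$ if and
only if $\cald^-(\Lambda)>(2/\pi)^n\det q$.
\end{cor}

Thus a generic sequence whose two densities equal $(2/\pi)^n$ is interpolating for all the weights $\alpha|z|^2$ with $\alpha>1$ and
sampling for all those with $\alpha<1$, just as the critical lattices of \cite{BMO} are in the plane.

For Gabor systems density is not sufficient even when $n=1$. For example, the first Hermite function fails to generate a frame on certain
lattices of density two \cite{LN}. Such failures are unstable as well.

\begin{thm}\label{maingabor}
Let $g\neq0$ satisfy \eqref{window} and let $\Lambda$ be a sequence in $\R^{2n}$.
\begin{itemize}
\item $\Lambda$ has arbitrarily small perturbations $Z$ for which $(g_z)_{z\in Z}$ is a Riesz sequence if and only if
$\cald^+(\Lambda)<1$.
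\item $\Lambda$ has arbitrarily small perturbations $Z$ for which $(g_z)_{z\in Z}$ is a frame for $L^2(\R^n)$ if and only if
$\cald^-(\Lambda)>1$.
\end{itemize}
\end{thm}

Landau \cite{La} proved that sampling sequences for $PW_S$ satisfy $\cald^-(\Lambda)\geq|S|$, and that interpolating sequences satisfy
$\cald^+(\Lambda)\leq|S|$. Our last result is a converse. It shows that the universal behaviour discovered in \cite{OU,MM} is the rule.

\begin{thm}\label{mainPW}
Let $\Lambda$ be any sequence in $\R^d$. A generic perturbation of $\Lambda$ is
\begin{itemize}
\item interpolating for $PW_S$ for every bounded open set $S$ with $|S|>\cald^+(\Lambda)$, and
\item sampling for $PW_S$ for every compact set $S$ with $|S|<\cald^-(\Lambda)$.
\end{itemize}
\end{thm}

\begin{rems}
Some form of (C) is needed. If $g$ is smooth and supported in $[0,1]$ then $\calh_g$ satisfies (A) and (B). However, no $\frac14$-perturbation
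of $2\Z\times\delta\Z$ gives a complete system, no matter how small $\delta$ is.

In general the displacements cannot be chosen to tend to zero at infinity, nor independently and uniformly at random in a ball. In either
case the lattice \eqref{product} would keep (almost surely, in the second case) arbitrarily large patches that are almost unperturbed.
These prevent both sampling and interpolation.

The theorems do not describe the exceptional sequences, and we make no attempt to estimate the sampling and interpolation constants.
\end{rems}

\section{Selectors}
Consider vectors $u_{\lambda,i}$ in a Hilbert space, where $\lambda$ runs over a countable set $\Lambda$ and $1\leq i\leq m$. A
\textit{selector} is a subfamily $(u_{\lambda,i(\lambda)})_{\lambda\in\Lambda}$. We shall find good selectors with the following theorem.

\begin{thm}[{\cite[Theorem 1.4]{MSS}}]\label{KS}
Let $\sigma,\tau>0$. Let $\xi_1,\dots,\xi_k$ be independent random vectors in a finite-dimensional Hilbert space, each taking finitely many
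values, with $\sum\E\,\xi_j\otimes\xi_j=\sigma I$ and $\E\|\xi_j\|^2\leq\tau$. Then
$\sum\xi_j\otimes\xi_j\leq(\sqrt\sigma+\sqrt\tau)^2I$ with positive probability.
\end{thm}

If we only know that $\sum\E\,\xi_j\otimes\xi_j\leq\sigma I$, we can make up the difference with short deterministic vectors. The
conclusion of the theorem then still holds, and more precisely, with positive probability,
\begin{equation}\label{centred}
\sum_j(\xi_j\otimes\xi_j-\E\,\xi_j\otimes\xi_j)\leq(2\sqrt{\sigma\tau}+\tau)I.
\end{equation}

The next lemma is close to results in \cite{BL,Bo}, and the repeated halving in its proof goes back to \cite{NOU}. We prove it in the form
that we need. What matters is that the two thresholds do not depend on $m$.

\begin{lemma}\label{select}
Put $S=\sum_{\lambda,i}u_{\lambda,i}\otimes u_{\lambda,i}$ and $a_\lambda=\sum_i\|u_{\lambda,i}\|^2$.
\begin{itemize}
\item[(i)] If $S\leq I$ and $a_\lambda\geq65$ for all $\lambda$, then some selector is a Riesz sequence.
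\item[(ii)] If $S=I$ and $a_\lambda\leq10^{-5}$ for all $\lambda$, then some selector is a frame.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By a diagonal argument it suffices to find, when $\Lambda$ is finite, a selector with lower Riesz bound $1/(25m)$. Discard the vectors
with $\|u_{\lambda,i}\|^2<1/m$. For each $\lambda$ the squared norms of the remaining ones add up to some $a'_\lambda\geq64$. Let
$\xi_{\lambda,1},\dots,\xi_{\lambda,64}$ be independent random vectors, each equal to $u_{\lambda,i}/\|u_{\lambda,i}\|$ with probability
$\|u_{\lambda,i}\|^2/a'_\lambda$. Theorem~\ref{KS} with $\sigma=\tau=1$ gives a realisation whose Gram matrix $G$ satisfies $G\leq4I$.

Now $I-G/4$ is the Gram matrix of some vectors $w_{\lambda,k}$, with $\|w_{\lambda,k}\|^2=3/4$ and
$\sum w_{\lambda,k}\otimes w_{\lambda,k}\leq I$. Choose one $k$ for each $\lambda$, independently and uniformly. Theorem~\ref{KS} with
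$\sigma=1/64$ and $\tau=3/4$ gives a choice for which the corresponding principal submatrix of $I-G/4$ has norm at most
$(1/8+\sqrt3/2)^2<0.99$. That submatrix of $G$ is therefore at least $I/25$. Undoing the normalisation costs at most a factor $m$.

(ii) We begin with the halving step. Suppose that finitely many pairs of vectors $v_j,v'_j$ have squared norms at most $\delta\leq1$, and
that $T=\sum(v_j\otimes v_j+v'_j\otimes v'_j)\leq2I$. Apply \eqref{centred}, with $\sigma=4$ and $\tau=4\delta$, to the vectors
$(v_j+v'_j,\,s_j(v_j-v'_j))$ in the doubled space, where the $s_j$ are independent random signs. The left side of \eqref{centred} is
$$\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad Y=\sum_js_j(v_j+v'_j)\otimes(v_j-v'_j).$$
Its largest eigenvalue is $\|Y\|$, so $\|Y\|\leq8\sqrt\delta+4\delta\leq12\sqrt\delta$ for some choice of signs. Moreover
$(Y+Y^*)/2=\sum s_j(v_j\otimes v_j-v'_j\otimes v'_j)$. Thus we can keep one vector $v''_j$ of each pair in such a way that
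\begin{equation}\label{halving}
\Bigl\|2\sum_jv''_j\otimes v''_j-T\Bigr\|\leq12\sqrt\delta.
\end{equation}

We may ignore the $\lambda$ with $a_\lambda=0$. Put
$$\pi_{\lambda,i}=\frac{\|u_{\lambda,i}\|^2}{2a_\lambda}+\frac1{2m},\qquad \xi_{\lambda,i}=\pi_{\lambda,i}^{-1/2}u_{\lambda,i}.$$
Then $\sum_i\pi_{\lambda,i}=1$, $\|\xi_{\lambda,i}\|^2\leq10^{-4}$ and $\sum\pi_{\lambda,i}\,\xi_{\lambda,i}\otimes\xi_{\lambda,i}=I$.

Fix a finite-dimensional subspace $E$ and project all the vectors onto it. Keep only a large finite set of indices $\lambda$, and
approximate the probabilities $\pi_{\lambda,i}$ by multiples of $2^{-k}$. This gives, for each such $\lambda$, a list of $2^k$ of the
vectors $P_E\xi_{\lambda,i}$, with repetitions, such that $S_k=2^{-k}\sum\xi\otimes\xi$ is within $1/10$ of the identity of $E$. Here the
sum runs over all the entries of all the lists.

Pair the entries within each list, and apply \eqref{halving} to the vectors $2^{-j/2}\xi$ for $j=k,k-1,\dots,1$ in turn. This halves the
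lists at each step, and the corresponding operators satisfy $\|S_{j-1}-S_j\|\leq0.12\cdot2^{-j/2}$. These errors add up to less than $0.3$.
So the requirement $S_j\leq2I$ is met at every step, and $S_0\geq I/2$ on $E$. Each list now has one entry. Since
$\pi_{\lambda,i}\geq1/(2m)$, we obtain a selector with
$$\sum_\lambda|\langle f,u_{\lambda,i(\lambda)}\rangle|^2\geq\frac1{4m}\|f\|^2,\qquad f\in E.$$
Finally let $E$ increase to a dense subspace, and pass to a subsequence along which each $i(\lambda)$ is eventually constant. The
inequality passes to the limit by dominated convergence, because $\sum_{\lambda,i}|\langle f,u_{\lambda,i}\rangle|^2$ is finite.
\end{proof}

\section{A stable form of Rado's theorem}
Rado's theorem says that a finite family of finite sets of vectors has a linearly independent selector if and only if any $k$ of the sets
span a space of dimension at least $k$. We replace dimension by the number of eigenvalues above a fixed level $t$.

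In this section $\Lambda$ is a sequence in $\R^d$, and $v_{\lambda,i}$, $1\leq i\leq m$, are vectors in a Hilbert space whose Gram matrix
$\langle v_{\lambda,i},v_{\mu,j}\rangle$ decays rapidly in $|\lambda-\mu|$. We write
$$T_\lambda=\sum_{i=1}^mv_{\lambda,i}\otimes v_{\lambda,i},\qquad T_U=\sum_{\lambda\in U}T_\lambda\quad\text{for }U\subset\Lambda.$$
By Schur's test $T_\Lambda$ is bounded.

\begin{thm}\label{rado}
Let $t>0$.
\begin{itemize}
\item[(i)] Suppose that, for every finite $U\subset\Lambda$, the operator $T_U$ has at least $66\,\#U$ eigenvalues that are $\geq t$. Then
some selector is a Riesz sequence.
\item[(ii)] Suppose that, for every finite $U\subset\Lambda$ including the empty set, $\langle T_{\Lambda\setminus U}f,f\rangle\geq t\|f\|^2$
on a closed subspace of codimension at most $10^{-6}\#U$. Then some selector is a frame.
\end{itemize}
\end{thm}

The level $t$ may be arbitrarily small compared with $\|T_\Lambda\|$, while the numerical constants stay the same. To reach the situation
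of Lemma~\ref{select} we must therefore change the norm, and the heart of the matter is to do so with bounded weights.

\begin{lemma}\label{weights}
Let $0<\alpha<\beta$ and $t>0$. Suppose that, for every finite $U\subset\Lambda$, the operator $T_U$ has at least $\beta\,\#U$ eigenvalues
that are $\geq t$. Then there is a bounded family of numbers $x_\lambda\geq1$ such that $T=I+\sum_\lambda x_\lambda T_\lambda$ satisfies
$$x_\lambda\tr(T^{-1}T_\lambda)\geq\alpha\quad\text{for all }\lambda\in\Lambda.$$
\end{lemma}
\begin{proof}
For finite $U$ let $E_U$ be the span of the eigenvectors of $T_U$ with eigenvalue at least $t$. Each $f\in E_U$ can be written as
$\sum_{\lambda\in U}\sum_ic_{\lambda,i}v_{\lambda,i}$ with $\sum|c_{\lambda,i}|^2\leq\|f\|^2/t$. Applying Schur's test to an off-diagonal
block of the Gram matrix we get, for every $N$,
\begin{equation}\label{tail}
\langle T_Wf,f\rangle\leq C_N\rho^{-N}\|f\|^2\quad\text{if }f\in E_U\text{ and }\operatorname{dist}(U,W)\geq\rho\geq1.
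\end{equation}
The constant $C_N$ does not depend on $U$, $W$ or $\rho$.

We now fix the parameters, in the following order. Choose $\gamma>0$ so that $\kappa=\beta/(\alpha(1+\gamma))>1$. Choose $L>0$ and then $N$
so that
$$(1+\|T_\Lambda\|)e^{-L}\leq\frac{\gamma t}2,\qquad \kappa^{N/(2d)}>e^L.$$
For a positive integer $J$ put $\rho=\kappa^{J/(2d)}$. A ball of radius $J\rho$ contains $O(J^d\kappa^{J/2})$ points of $\Lambda$. We can
therefore fix $J$ so large that
\begin{equation}\label{J}
C_Ne^{JL}\rho^{-N}\leq\frac{\gamma t}2\quad\text{and}\quad\sup_x\#\bigl(\Lambda\cap\overline{B(x,J\rho)}\bigr)<\kappa^J.
\end{equation}
Put $M=(J+1)L$. We shall find weights with $1\leq x_\lambda\leq e^M$.

Let $F\subset\Lambda$ be finite, and let $y$ be a point of $[0,M]^F$ at which
$$\Phi(y)=\log\det\Bigl(I+\sum_{\lambda\in F}e^{y_\lambda}T_\lambda\Bigr)-\alpha\sum_{\lambda\in F}y_\lambda$$
attains its minimum. The determinant is that of a finite rank perturbation of the identity. Write
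$T=I+\sum_{\lambda\in F}e^{y_\lambda}T_\lambda$ and $a_\lambda=e^{y_\lambda}\tr(T^{-1}T_\lambda)$. Since
$\partial\Phi/\partial y_\lambda=a_\lambda-\alpha$, we have
\begin{equation}\label{euler}
a_\lambda\leq\alpha\ \text{ if }y_\lambda>0,\qquad a_\lambda\geq\alpha\ \text{ if }y_\lambda<M.
\end{equation}

We claim that $y_\lambda<M$ for every $\lambda\in F$. Suppose instead that $y_{\lambda_0}=M$, and consider the increasing sets
$$U_j=\{\lambda\in F:\ y_\lambda\geq M-jL,\ |\lambda-\lambda_0|\leq j\rho\},\qquad0\leq j\leq J.$$
They contain $\lambda_0$, and $y$ is positive on all of them. We shall show that their cardinalities grow exponentially.

Fix $j<J$, put $s=e^{M-jL}$, and let $T'=\sum_{\lambda\in U_{j+1}}e^{y_\lambda}T_\lambda$. For a unit vector $f\in E_{U_j}$ we have
$$\langle T'f,f\rangle\geq s\langle T_{U_j}f,f\rangle\geq st.$$
A point $\lambda\in F\setminus U_{j+1}$ either has $e^{y_\lambda}<se^{-L}$, or lies at distance more than $\rho$ from $U_j$. In the second
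case we use \eqref{tail} and $e^{y_\lambda}\leq e^M\leq se^{JL}$. Since also $1\leq se^{-L}$, we obtain
$$\langle(T-T')f,f\rangle\leq se^{-L}(1+\|T_\Lambda\|)+sC_Ne^{JL}\rho^{-N}\leq\gamma st.$$
Hence $\langle Tf,f\rangle\leq(1+\gamma)\langle T'f,f\rangle$ on $E_{U_j}$. By the min-max principle the positive operator
$T^{-1/2}T'T^{-1/2}$ has at least $\dim E_{U_j}$ eigenvalues that are $\geq1/(1+\gamma)$. Together with \eqref{euler} this gives
$$\alpha\,\#U_{j+1}\geq\sum_{\lambda\in U_{j+1}}a_\lambda=\tr(T^{-1/2}T'T^{-1/2})\geq\frac{\beta\,\#U_j}{1+\gamma}.$$
So $\#U_{j+1}\geq\kappa\,\#U_j$ and $\#U_J\geq\kappa^J$, contrary to \eqref{J}. This proves the claim, and \eqref{euler} now shows that
$a_\lambda\geq\alpha$ for all $\lambda\in F$.

Finally let $F$ increase to $\Lambda$, and note that $M$ does not depend on $F$. Along a subsequence each $e^{y_\lambda}$ converges to some
$x_\lambda\in[1,e^M]$. The operators $T$ then converge strongly. They are all $\geq I$, so their inverses also converge strongly. Since
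$T_\lambda$ has finite rank, the inequality $a_\lambda\geq\alpha$ passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rado}]
(i) Apply Lemma~\ref{weights} with $\alpha=65$ and $\beta=66$, and put $u_{\lambda,i}=\sqrt{x_\lambda}\,T^{-1/2}v_{\lambda,i}$. Then
$\sum u_{\lambda,i}\otimes u_{\lambda,i}=I-T^{-1}\leq I$ and $\sum_i\|u_{\lambda,i}\|^2\geq65$. By Lemma~\ref{select}(i) some selector of
$(u_{\lambda,i})$ is a Riesz sequence. So is the same selector of $(v_{\lambda,i})$, because $T$ and the numbers $x_\lambda$ are bounded
above and below.

(ii) We apply Lemma~\ref{weights} to the relations between the vectors. Let $Af=(\langle f,v_{\lambda,i}\rangle)_{\lambda,i}$, so that
$A^*A=T_\Lambda$. The hypothesis for $U=\emptyset$ gives $T_\Lambda\geq tI$. Hence the range $\mathcal R$ of $A$ is closed in
$\ell^2(\Lambda\times\{1,\dots,m\})$, and the Gram matrix $AA^*$ has no spectrum in $(0,t)$. The orthogonal projection $P$ onto
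$\mathcal R$ is therefore a Riesz projection of $AA^*$, and it decays rapidly. Let $e_{\lambda,i}$ be the standard basis and put
$$w_{\lambda,i}=(I-P)e_{\lambda,i}\in\mathcal R^\perp.$$
These vectors have Gram matrix $I-P$, and $\sum w_{\lambda,i}\otimes w_{\lambda,i}$ is the identity of $\mathcal R^\perp$.

Let $U$ be finite, let $\chi_U$ be the projection onto the coordinates $(\lambda,i)$ with $\lambda\in U$, and put
$t'=t/(t+\|T_\Lambda\|)$. By hypothesis $\|\chi_Uh\|^2\leq(1-t')\|h\|^2$ for $h$ in a subspace of $\mathcal R$ of codimension at most
$10^{-6}\#U$. So $P\chi_UP$ has at most $10^{-6}\#U$ eigenvalues greater than $1-t'$, and the same is true of $\chi_UP\chi_U$. Consequently
the matrix $\chi_U(I-P)\chi_U$, which has order $m\,\#U$, has at least $(m-10^{-6})\#U$ eigenvalues that are $\geq t'$. Its non-zero
eigenvalues are those of $\sum_{\lambda\in U}\sum_iw_{\lambda,i}\otimes w_{\lambda,i}$.

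Thus Lemma~\ref{weights} applies to the vectors $w_{\lambda,i}$ in $\mathcal R^\perp$, with $\alpha=m-10^{-5}$ and $\beta=m-10^{-6}$. Let
$x_\lambda$ and $T$ be what it provides, and let $X$ be multiplication by $1+x_\lambda$. Then $T$ is the compression of $X$ to
$\mathcal R^\perp$. The orthogonal projection onto $X^{1/2}\mathcal R^\perp$ is therefore
$$\Pi=X^{1/2}(I-P)T^{-1}(I-P)X^{1/2},$$
and for each $\lambda$
$$\sum_i\langle\Pi e_{\lambda,i},e_{\lambda,i}\rangle=(1+x_\lambda)\sum_i\langle T^{-1}w_{\lambda,i},w_{\lambda,i}\rangle\geq m-10^{-5}.$$
The orthogonal complement of $X^{1/2}\mathcal R^\perp$ is $X^{-1/2}\mathcal R$. In that space the vectors
$u_{\lambda,i}=(I-\Pi)e_{\lambda,i}$ satisfy the hypotheses of Lemma~\ref{select}(ii). So there is a selector with
$$\sum_\lambda|h_{\lambda,i(\lambda)}|^2\gtrsim\|h\|^2,\qquad h\in X^{-1/2}\mathcal R.$$
Since $X$ is diagonal, bounded and invertible, the same estimate holds for $h\in\mathcal R$. Taking $h=Af$ we get
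$\sum_\lambda|\langle f,v_{\lambda,i(\lambda)}\rangle|^2\gtrsim\|Af\|^2\geq t\|f\|^2$.
\end{proof}

\section{Proofs}
Let $\calh$ be admissible. We first prove Theorem~\ref{main} with a loss in the density, but for every localised subspace. The factor lost
depends neither on the subspace nor on $\epsilon$.

\begin{lemma}\label{layer}
Let $V$ be a localised subspace of $\calh$, let $\Lambda$ be a sequence and let $0<\epsilon\leq1$.
\begin{itemize}
\item[(i)] If $\cald^-_\calh(V)>10^7\,\cald^+_\calh(\Lambda)$, some $\epsilon$-perturbation of $\Lambda$ is interpolating for $V$.
\item[(ii)] If $\cald^-_\calh(\Lambda)>10^7\,\cald^+_\calh(V)$, some $\epsilon$-perturbation of $\Lambda$ is sampling for $V$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case we shall fix a large $R$, take $t$ and $p_1,\dots,p_m$ from Lemma~\ref{propag}, and apply Theorem~\ref{rado} to the vectors
$v_{\lambda,i}=P_Vk_{\lambda+p_i}$ in $V$. Their Gram matrix decays rapidly, their selectors correspond to $\epsilon$-perturbations of
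$\Lambda$, and
$$\langle T_Uf,f\rangle=\sum_{\lambda\in U}\sum_i|f(\lambda+p_i)|^2,\qquad f\in V.$$
As in \cite{La}, we count dimensions with the operators $C_\Omega f=P_V(\chi_\Omega f)$ on $V$, where $\Omega$ is a bounded set. They
satisfy $0\leq C_\Omega\leq I$ and
$$\langle C_\Omega f,f\rangle=\int_\Omega|f|^2,\qquad\tr C_\Omega=\nu_V(\Omega),\qquad
\tr(C_\Omega-C_\Omega^2)=\int_\Omega\int_{\Omega^c}|K_V|^2.$$

(i) For large cubes $Q$ of side $R$ we have $\nu_V(Q)\gtrsim R^d$, while $\int_Q\int_{Q^c}|K_V|^2=O(R^{d-1})$. So we can fix $R$ such that
all $Q\in\calq_R$ satisfy
$$\nu_V(Q)\geq10^7\,\#(\Lambda\cap Q)\quad\text{and}\quad\int_Q\int_{Q^c}|K_V|^2\leq\frac14\nu_V(Q).$$
Given a finite $U\subset\Lambda$, let $\Omega$ be the union of the cubes that meet $U$. The function $s-2(s-s^2)$ is at most $0$ on
$[0,1/2]$ and at most $1$ on $[1/2,1]$. Hence the number of eigenvalues of $C_\Omega$ that exceed $1/2$ is at least
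$$\tr C_\Omega-2\tr(C_\Omega-C_\Omega^2)\geq\frac12\nu_V(\Omega)\geq66\,\#U.$$
On the span of the corresponding eigenvectors Lemma~\ref{propag} gives $\langle T_Uf,f\rangle\geq t\|f\|^2$. By the min-max principle the
hypothesis of Theorem~\ref{rado}(i) holds.

(ii) Fix $R$ such that $\#(\Lambda\cap Q)>10^7\,\nu_V(Q)$ for all $Q\in\calq_R$. In particular every cube meets $\Lambda$. Given a finite
$U\subset\Lambda$, let $\Omega$ be the union of the cubes that contain no point of $\Lambda\setminus U$. There are finitely many of them,
and $\nu_V(\Omega)\leq10^{-7}\#U$. So $C_\Omega$ has at most $10^{-6}\#U$ eigenvalues that exceed $1/2$. If $f\in V$ is orthogonal to the
corresponding eigenvectors, then $\int_{\Omega^c}|f|^2\geq\frac12\|f\|^2$. Lemma~\ref{propag}, applied to $\Lambda\setminus U$ and
$\Omega^c$, gives $\langle T_{\Lambda\setminus U}f,f\rangle\geq t\|f\|^2$. This is the hypothesis of Theorem~\ref{rado}(ii).
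\end{proof}

We now remove the loss. Openness in Theorem~\ref{main} was proved in Lemma~\ref{stable}. All elements of $\calp(\Lambda)$ have the same
densities, so it suffices to find one suitable $\epsilon$-perturbation of $\Lambda$ for each $\epsilon\in(0,1]$.

\begin{proof}[Proof of Theorem~\ref{main}, interpolation]
Put $\theta=1-\cald^+_\calh(\Lambda)>0$ and fix an integer $r>2\cdot10^7/\theta$. Take $R$ so large that $\nu(Q)\geq r$ and
$\#(\Lambda\cap Q)\leq\nu(Q)$ for all $Q\in\calq_R$. Share the points of each cube as evenly as possible among $r$ subsequences
$\Lambda_1,\dots,\Lambda_r$. Each receives at most $\nu(Q)/r+1\leq2\nu(Q)/r$ points of $Q$, so
$$10^7\,\cald^+_\calh(\Lambda_j)\leq\frac{2\cdot10^7}r<\theta.$$
Suppose that we have found an $\epsilon$-perturbation $Z$ of $\Lambda_1\cup\dots\cup\Lambda_{j-1}$ that is interpolating for $\calh$. (For
$j=1$ it is empty.) By Lemma~\ref{zeros} the subspace $\calh_Z$ is localised, and
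$$\cald^-_\calh(\calh_Z)=1-\cald^+_\calh(Z)\geq\theta.$$
Lemma~\ref{layer}(i) provides an $\epsilon$-perturbation $W$ of $\Lambda_j$ that is interpolating for $\calh_Z$, and then $Z\cup W$ is
interpolating for $\calh$. After $r$ steps we have an interpolating $\epsilon$-perturbation of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, sampling]
Put $\theta=\cald^-_\calh(\Lambda)-1>0$ and fix $\delta\in(0,1/2)$ with $2\cdot10^7\delta<\theta$. Take $R$ so large that
$\#(\Lambda\cap Q)\geq\nu(Q)\geq1/\delta$ for all $Q\in\calq_R$. Form $\Lambda'$ by choosing $\lfloor(1-\delta)\nu(Q)\rfloor$ points of
$\Lambda$ in each cube, and let $\Lambda''=\Lambda\setminus\Lambda'$. Then
$$1-2\delta\leq\cald^-_\calh(\Lambda')\leq\cald^+_\calh(\Lambda')\leq1-\delta,\qquad\cald^-_\calh(\Lambda'')\geq\theta.$$
By the part already proved, $\Lambda'$ has an $\epsilon$-perturbation $Z$ that is interpolating for $\calh$. By Lemma~\ref{zeros} the
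subspace $\calh_Z$ is localised and $\cald^+_\calh(\calh_Z)\leq2\delta$. Lemma~\ref{layer}(ii) provides an $\epsilon$-perturbation $W$ of
$\Lambda''$ that is sampling for $\calh_Z$, and then $Z\cup W$ is sampling for $\calh$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{mainfock} and~\ref{maingabor}]
The spaces $\calf^2_\phi$ and $\calh_g$ are admissible. For the first, Lemma~\ref{fock} gives $\cald^\pm_\calh=(\pi/2)^n\cald^\pm_\phi$.
For the second, $\cald^\pm_\calh=\cald^\pm$. So the density conditions are sufficient by Theorem~\ref{main}.

For the necessity we quote the strict density inequalities: in these spaces every interpolating sequence has $\cald^+_\calh<1$ and every
sampling sequence has $\cald^-_\calh>1$. This is proved in \cite{GHOR} for all weights satisfying \eqref{hess}, and in \cite{GOR} for all
windows in the Feichtinger algebra, which contains the Schwartz class. Bounded perturbations do not change the densities, so the
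inequalities hold for $\Lambda$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{forms}]
The density conditions are necessary by Theorem~\ref{mainfock}. By the same theorem and Baire's theorem, for a generic $Z$ they are
sufficient for all forms with coefficients in $\mathbb Q+i\mathbb Q$. It remains to prove a monotonicity property. Let $q=q'+q''$, with
$q'$ and $q''$ positive definite.

The Gram matrix of the normalised kernels of $\calf^2_q$ on $Z$ is the entrywise product of those for $q'$ and $q''$. By the Schur product
theorem, if $Z$ is interpolating for $\calf^2_{q'}$ then it is interpolating for $\calf^2_q$.

Next, for each $w\in\C^n$ there is an entire function $e_w$, the exponential of an affine function, with
$|e_w(z)|e^{-q''(z)}=e^{-q''(z-w)}$. Suppose that $Z$ is sampling for $\calf^2_q$ and that $f\in\calf^2_{q'}$. Applying the sampling
inequality to $fe_w$ and integrating in $w$, we get the sampling inequality for $f$. So $Z$ is sampling for $\calf^2_{q'}$.

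Every positive definite form can be approximated from above and from below by rational ones, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainPW}]
For the spaces of Lemma~\ref{PW} we have $\cald^\pm_\calh=\cald^\pm/s(\calh)$. There are countably many of them. By Theorem~\ref{main} and
Baire's theorem, a generic perturbation $Z$ of $\Lambda$ is interpolating for all those with $s(\calh)>\cald^+(\Lambda)$, and sampling for
all those with $s(\calh)<\cald^-(\Lambda)$. If $S$ is bounded and open and $|S|>\cald^+(\Lambda)$, then $PW_S$ contains a space of the
first kind, so $Z$ is interpolating for $PW_S$. If $S$ is compact and $|S|<\cald^-(\Lambda)$, then $PW_S$ is contained in a space of the
second kind, so $Z$ is sampling for $PW_S$.
\end{proof}

\end{document}
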